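\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Infinitely many special Lagrangian fibrations]
{Infinitely many special Lagrangian fibrations in a single Calabi--Yau manifold}
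\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that each Calabi--Yau hypersurface in a nonempty open set, in every dimension at least two, contains embedded special Lagrangian tori in infinitely many non-proportional homology classes with respect to its Ricci-flat metric. Each torus is a fibre of a special Lagrangian fibration of an open subset. As a corollary, their phases are dense and their number grows quadratically with the volume. The main tool is a version of McLean's deformation theorem whose constants do not depend on the size of the torus. We also construct metrics with holonomy $\mathrm{SU}(n)$ for which each of these fibrations fills almost all of the volume.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The analogy between closed geodesics on flat surfaces and special Lagrangian submanifolds \cite{DHKK,Fil,AFL} suggests that, on a compact Calabi--Yau manifold with a fixed Ricci-flat metric in a rational class,
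\begin{enumerate}
\item the phases of the closed special Lagrangians should be dense in the circle;
\item the number of non-proportional classes represented by connected special Lagrangians of volume at most $V$ should grow like a positive power of $V$.
\end{enumerate}
For flat surfaces, the density of directions and a quadratic lower bound are theorems of Masur \cite{Ma1,Ma2}. For K3 surfaces, hyperK\"ahler rotation turns both statements into statements about holomorphic curves. See \cite{EM} for the use of this rotation in higher dimensions.

No rotation is available when the holonomy is $\mathrm{SU}(n)$ with $n\geq 3$, and special Lagrangians are then hard to find. The known ones include real loci \cite{Bry}, vanishing spheres \cite{HS}, submanifolds near an adiabatic limit \cite{CL} (see also \cite{Li2}), and the torus fibres predicted by Strominger--Yau--Zaslow \cite{SYZ}, which Li constructed on most of the volume near certain large complex structure limits \cite{Li}. A metric has finitely many real structures. The other constructions perturb one model at a time, and how close the metric must be to the limit depends on the model. They therefore give only finitely many classes for any one metric. To our knowledge the following question has remained open.

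\begin{question}\label{question}
Can a single Ricci-flat metric with holonomy $\mathrm{SU}(n)$, $n\geq 3$, on a compact manifold have embedded special Lagrangians in infinitely many non-proportional homology classes? Can they satisfy (1) and (2), and can they be fibres of special Lagrangian torus fibrations?
\end{question}

The closest earlier work is non-compact. Collins--Jacob--Lin lifted special Lagrangians from a smooth anti-canonical divisor to the Tian--Yau metric on its complement. In dimension two they proved the following.

\begin{theorem}[cf.~\cite{CJL}]
Let $D$ be a smooth anti-canonical curve in a del Pezzo surface $Y$. Every primitive class in $\mathrm{H}_1(D,\Z)$ gives a special Lagrangian torus fibration of $Y\setminus D$ with respect to the Tian--Yau metric.
\end{theorem}

In higher dimensions their lifts lie far out in the end, at a distance which depends on the submanifold being lifted. In this paper we place infinitely many of them in one compact region, and we show that all of them survive one perturbation of the metric. This answers Question \ref{question} affirmatively.

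\begin{theorem}[=Theorem \ref{thm:hyp} and Proposition \ref{prop:conseq}]\label{thm:main}
For every $n\geq 2$ there is a nonempty set of smooth hypersurfaces $X\subset \PP^{n+1}$ of degree $n+2$, open in the classical topology, with the following property. Equip $X$ with the Ricci-flat metric in the hyperplane class. There are a subgroup $\Gamma\cong\Z^2$ of $\mathrm{H}_n(X,\Z)$ and a nonempty open set $U\subset X$ such that:
\begin{enumerate}
\item[(a)] every primitive element of $\Gamma$ is the fibre class of a smooth special Lagrangian torus fibration of an open set containing $U$;
\item[(b)] the phases of these fibrations are dense, and the number of them with fibre volume at most $V$ is asymptotic to $cV^2$ for some $c>0$;
\item[(c)] for every $\theta$, some open set containing $U$ is smoothly foliated by complete special Lagrangians of phase $\theta$. For all but countably many $\theta$, the leaves are copies of $T^{n-1}\times\R$ whose closures have dimension $n+1$.
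\end{enumerate}
\end{theorem}

\begin{remark}
Long closed leaves approximate dense ones, so one expects small divisors. Indeed, Moser's persistence theorems for minimal and pseudo-holomorphic foliations assume a Diophantine condition \cite{Mo1,Mo2}. None is needed here because the special Lagrangian equations are the vanishing of \emph{closed} forms. The error terms are then exact with controlled primitives, and we never use a Poincar\'e inequality on a leaf.
\end{remark}

For quintic threefolds, hyperK\"ahler rotation and the Torelli theorem show that no special choice of degeneration is needed.

\begin{theorem}[=Theorem \ref{thm:quintic}]
Let $X_\tau$ be a transverse degeneration of quintic threefolds to the union of a hyperplane and a quartic. For every sufficiently small $\tau\neq0$, the Ricci-flat metric on $X_\tau$ has embedded special Lagrangian tori in infinitely many non-proportional classes, with phases dense in an arc.
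\end{theorem}

In the last part of the paper we make the fibred regions large.

\begin{theorem}[=Theorem \ref{thm:kummer}]
For every $n\geq 3$ and $\epsilon>0$ there is a compact Calabi--Yau $n$-fold with holonomy $\mathrm{SU}(n)$ for which (a)--(c) hold and each of the fibred or foliated open sets has volume greater than $(1-\epsilon)\operatorname{Vol}(X)$.
\end{theorem}

\begin{remark}
We prove (1), and the lower bound in (2), on open subsets of moduli. We do not prove them for every Calabi--Yau manifold. We also do not claim that the fibrations extend, with singular fibres, to all of $X$.
\end{remark}

\section{Deformations of special Lagrangian foliations}\label{sec:mclean}

In this section we prove the deformation theorem on which the paper rests. A \emph{Calabi--Yau structure} $(\omega,\Omega)$ is a K\"ahler form together with a parallel holomorphic volume form such that $\re\Omega$ has comass one. We write $g$ and $J$ for the metric and the complex structure. An oriented $n$-dimensional submanifold $L$ is \emph{special Lagrangian of phase $\theta$} if $\omega|_L=0$ and $\Omega|_L=e^{i\theta}\mathrm{vol}_L$. On any Lagrangian, $\Omega|_L/\mathrm{vol}_L$ has modulus one.

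\subsection{Linear foliations of torus bundles}
Let us fix the following notation.
\begin{itemize}
\item $p\colon N\to T^2=\R^2/\Z^2$ is a principal $T^{n-1}$-bundle with a connection of constant curvature, and $e_2,\dots,e_n$ are the generators of the action.
\item $P=N\times T^{n-1}$. Its \emph{standard frame} consists of the horizontal lifts of $\partial_x,\partial_y$, the fields $e_2,\dots,e_n$, and the coordinate fields of the second factor. The only bracket which can be nonzero is that of the two horizontal lifts, and it is a constant combination of $e_2,\dots,e_n$. Thus $N$ and $P$ are nilmanifolds, and the forms with constant coefficients compute their real cohomology \cite{Nom}.
\item For a unit vector $v\in S^1$, let $e_1$ be its horizontal lift. The commuting fields $e_1,\dots,e_n$ span an oriented foliation, whose leaves $p^{-1}(z+\R v)\times\{b\}$ we call \emph{$v$-leaves}.
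\end{itemize}
We call $v$ \emph{rational} if $\R v\cap\Z^2\neq0$. In that case the $v$-leaves are $n$-tori, and they are the fibres of a fibre bundle $P\to T^n$. Otherwise each leaf is a copy of $T^{n-1}\times \R$ which is dense in $N\times\{b\}$. In the rest of this section $n\geq 2$ and $v$ is rational, and \emph{no constant depends on $v$}.

\begin{lemma}\label{lem:primitive}
Let $\eta$ be a closed form on $P$ which is exact on some $v$-leaf. Then there is a form $\gamma$ on $P$ such that $\eta=d\gamma$ on every $v$-leaf and $\|\gamma\|_{C^k}\leq C_k\|\eta\|_{C^{k+1}}$ for all $k$.
\end{lemma}

\begin{proof}
Fix a linear choice of constant representatives for $\mathrm{H}^*(P,\R)$. Hodge theory on $P$ gives $\eta=\eta_0+d\gamma$, where $\eta_0$ has constant coefficients and $\gamma$ satisfies the stated bounds. The restriction of $\eta_0$ to a leaf has constant coefficients in the frame $e_1,\dots,e_n$, with the same constants on all leaves. A constant form on a torus is exact only if it is zero.
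\end{proof}

From now on forms on $P$ are leafwise forms, and $d$ is the leafwise differential. We identify a leafwise form with its coefficients in the frame $e_1,\dots,e_n$, and $\|\cdot\|_k$ denotes their $H^k(P)$ norm. This norm includes derivatives transverse to the leaves. For a $1$-form $u$ we put
\[
Du=(e_iu_j)_{1\leq i,j\leq n},\qquad \tn{u}_k=\|(u,Du)\|_k .
\]
A field $\xi$ of the standard frame preserves the foliation. Hence the Lie derivative $\cL_\xi$ acts on leafwise forms and commutes with $d$. On coefficients it is $\xi$ plus a bounded constant matrix. For the use of such fields in leafwise Hodge theory, compare \cite{AK}.

Put $s=n+2$. Since $\dim P=2n$, the space $H^s(P)$ is an algebra which embeds in $C^1(P)$. Given $\Lambda\geq2$, we write $A\lesssim B$ for $A\leq\Lambda^CB$, where $C$ depends only on the data that have been fixed.

\begin{lemma}\label{lem:linear}
Let $S$ be the Hodge star, acting on $1$-forms, of a smooth leafwise metric. Suppose that the matrix of this metric and its inverse have $C^{s+1}(P)$ norm $\lesssim1$. For a smooth $1$-form $\alpha$ and a smooth $(n-1)$-form $\beta$, there is a unique smooth $1$-form $u=G(\alpha,\beta)$ such that $u-\alpha$ is exact on each leaf and $d(Su)=d\beta$. For $0\leq k\leq s$ it satisfies
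\begin{align}
\|u\|_k&\lesssim\|(\alpha,\beta)\|_k,\label{eq:lin0}\\
\tn{u}_k&\lesssim\|(\alpha,\beta,d\alpha,d\beta)\|_k.\label{eq:lin1}
\end{align}
\end{lemma}

\begin{proof}
Write $u=\alpha+dh$. On each leaf $L$ we have to solve the Poisson equation $dS\,dh=d(\beta-S\alpha)$, whose right side has integral zero. The solution of mean zero is unique. It is smooth on $P$ because the leaves form a smooth bundle of closed manifolds. By Stokes' theorem,
\[
\int_L dh\wedge S\,dh=\int_L dh\wedge(\beta-S\alpha).
\]
Hence $\|dh\|_{L^2(L)}\lesssim\|(\alpha,\beta)\|_{L^2(L)}$. Squaring and integrating over the space of leaves gives \eqref{eq:lin0} for $k=0$. Note that $h$ itself is never estimated.

For $\xi$ in the standard frame, differentiating the defining conditions gives
\[
\cL_\xi u=G\bigl(\cL_\xi\alpha,\ \cL_\xi\beta-(\cL_\xi S)u\bigr),
\]
and \eqref{eq:lin0} follows by induction on $k$.

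Finally, $du=d\alpha$ and $d(Su)=d\beta$. By Cartan's formula, $\cL_{e_i}u-\iota_{e_i}d\alpha$ and $\cL_{e_i}(Su)-\iota_{e_i}d\beta$ are exact. Therefore
\[
\cL_{e_i}u=G\bigl(\iota_{e_i}d\alpha,\ \iota_{e_i}d\beta-(\cL_{e_i}S)u\bigr).
\]
The coefficients of $\cL_{e_i}u$ are the $e_iu_j$, so \eqref{eq:lin1} follows from \eqref{eq:lin0}.
\end{proof}

\subsection{A uniform version of McLean's theorem}
Let $W$ be a compact domain in a $2n$-manifold with a fixed reference metric $g_0$, which we use to define $C^k$ norms. Put $r=n+8$. A Calabi--Yau structure defined near $W$ is \emph{$\Lambda$-bounded} if $g,J,\omega,\Omega$ have $C^r(W)$ norm at most $\Lambda$ and $g\geq\Lambda^{-1}g_0$. Fix also a relatively compact subset $\mathfrak F$ of $C^\infty(P,\operatorname{int}W)$.

\begin{theorem}\label{thm:mclean}
There is a constant $C$, depending only on $P$, $W$, $g_0$ and $\mathfrak F$, with the following property. Let $(\omega,\Omega)$ be $\Lambda$-bounded and put $\psi=-\im\Omega$. Let $v$ be rational. Suppose that $f\in\mathfrak F$ restricts to a special Lagrangian immersion of phase $0$ on each $v$-leaf, with $|df(e)|_{g_0}\geq\Lambda^{-1}|e|$ for vectors $e$ tangent to the leaves. Let $\omega',\psi'$ be smooth closed real forms whose pull-backs to some $v$-leaf are exact, and assume that
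\[
\|\omega'-\omega\|_{C^r}+\|\psi'-\psi\|_{C^r}\leq\varepsilon\leq\Lambda^{-C}.
\]
Then there is a smooth map $f'\colon P\to W$, at $C^1$ distance $\lesssim\varepsilon$ from $f$, such that $f'^*\omega'$ and $f'^*\psi'$ vanish on every $v$-leaf.

If $\Lambda$ is fixed and $g,J,\omega,\Omega,\omega',\psi'$ range over $C^\infty$-bounded sets, then so does $f'$, uniformly in $v$ and $f$.
\end{theorem}

\begin{proof}
\emph{Step 1: the equations.} By Lemma \ref{lem:primitive}, applied to $f^*(\omega'-\omega)$ and $f^*(\psi'-\psi)$, we have on the leaves
\[
f^*\omega'=d\alpha_0,\qquad f^*\psi'=d\beta_0,\qquad \|(\alpha_0,\beta_0)\|_{C^{r-1}}\lesssim\varepsilon .
\]
Let $S$ and $\sharp$ refer to the leafwise metric $f^*g$. For a $1$-form $u$ put $V_u=-J\,df(u^\sharp)$. As in McLean's work \cite{McL}, the identities $\omega(J\cdot,\cdot)=-g$ and $\iota_{Je}\Omega=i\,\iota_e\Omega$ give
\begin{equation}\label{eq:mclean}
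f^*(\iota_{V_u}\omega)=u,\qquad f^*(\iota_{V_u}\psi)=Su.
\end{equation}
Using the exponential map of $g_0$, put $H_u(x,\mu)=\exp_{f(x)}(\mu V_u(x))$ for $\mu\in[0,1]$, and $f_u=H_u(\cdot,1)$. These maps take values in $W$ when $|u|$ is less than a fixed negative power of $\Lambda$. For a closed form $\eta$ on $W$, the homotopy formula reads
\begin{equation}\label{eq:homotopy}
f_u^*\eta=f^*\eta+dK_\eta(u),\qquad K_\eta(u)=\int_0^1\iota_{\partial_\mu}H_u^*\eta\;d\mu .
\end{equation}
The value of $K_\eta(u)$ at $x$ is a smooth function of $(x,u(x),Du(x))$. By \eqref{eq:homotopy}, \emph{so is the value of $dK_\eta(u)$}. Define
\[
R_1(u)=u-\alpha_0-K_{\omega'}(u),\qquad R_2(u)=Su-\beta_0-K_{\psi'}(u).
\]
Then
\begin{equation}\label{eq:dR}
dR_1(u)=du-f_u^*\omega',\qquad dR_2(u)=d(Su)-f_u^*\psi'.
\end{equation}
If $u=G(R_1(u),R_2(u))$, then $du=dR_1(u)$ and $d(Su)=dR_2(u)$. By \eqref{eq:dR}, the map $f'=f_u$ then solves our problem.

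\emph{Step 2: the contraction.} With $w=(u,Du)$, write
\[
R(u):=(R_1,R_2,dR_1,dR_2)(u)=\cR(x,w)=\cR_0(x,w)+\cR_1(x,w).
\]
Here $\cR_0$ is the same expression for $\omega'=\omega$, $\psi'=\psi$ and $\alpha_0=\beta_0=0$. By \eqref{eq:mclean}, the linearizations of $K_\omega$ and $K_\psi$ at $0$ are $u$ and $Su$. Hence those of $dK_\omega$ and $dK_\psi$ are $du$ and $d(Su)$. Since $w(x)$ can be prescribed at any given point, $\cR_0$ vanishes to second order at $w=0$.

On a ball in $w$ whose radius is a negative power of $\Lambda$, we have $\|\cR_0\|_{C^{s+2}}\lesssim1$. Since $K_\eta$ is linear in $\eta$, we also have $\|\cR_1\|_{C^{s+2}}\lesssim\varepsilon$. Taylor's formula and the composition estimate in the algebra $H^s(P)$ now give
\begin{equation}\label{eq:quad}
\|R(0)\|_s\lesssim\varepsilon,\qquad \|R(u)-R(\tilde u)\|_s\lesssim(\delta+\varepsilon)\,\tn{u-\tilde u}_s,
\qquad \sup_P|\partial_w\cR(x,w)|\lesssim\delta+\varepsilon
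\end{equation}
whenever $\tn{u}_s,\tn{\tilde u}_s\leq\delta$ and $\delta$ is less than a fixed negative power of $\Lambda$.

Let $A\lesssim 1$ be a constant for which \eqref{eq:lin1} holds for all $k\leq s$. Choose $\delta=\Lambda^{-C_1}$ so small that, for $\varepsilon\leq\delta$, the Lipschitz constant and the supremum in \eqref{eq:quad} are at most $1/(2A)$. Then choose $C\geq C_1$ so large that $A\|R(0)\|_s\leq\delta/2$. The smooth forms
\[
u_0=0,\qquad u_{j+1}=G(R_1(u_j),R_2(u_j))
\]
remain in the ball of radius $\delta$ and satisfy $\tn{u_{j+1}-u_j}_s\leq2^{-j}\tn{u_1}_s$. They converge to a form $u$ with $\|u\|_{C^1}\lesssim\tn{u}_s\lesssim\varepsilon$. Lemma \ref{lem:higher} below shows that the convergence is smooth. Thus $u$ is a fixed point, and the same lemma gives the last assertion.
\end{proof}

We postpone the proof of the next lemma to Appendix \ref{app}.

\begin{lemma}\label{lem:higher}
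For every $k$ we have $\sup_j\tn{u_j}_k<\infty$. The bound depends only on $k$, $\Lambda$, the fixed data, and finitely many derivatives of $g,J,\omega,\Omega,\omega',\psi'$.
\end{lemma}

\section{Rotating families of special Lagrangian fibrations}

In this section we introduce the structure that will be passed from one dimension to the next. Put $Q=[-1,1]^{n-1}$, and define the $v$-leaves of $N\times Q$ as before. Let $p^!\colon\Z^2=\mathrm{H}_1(T^2,\Z)\to\mathrm{H}_n(N,\Z)$ be the homomorphism which sends a cycle to its preimage. For primitive $m\in\Z^2$, the class $p^!m$ is that of an $m/|m|$-leaf.

\begin{definition}\label{def:family}
Let $(X,\omega,\Omega)$ be a Calabi--Yau $n$-fold, not necessarily compact, and let $I\subset S^1$ be a nonempty open arc or the whole circle. A \emph{rotating family over $I$} is a family of smooth embeddings $F_v\colon N\times Q\to X$, indexed by the rational $v\in I$, such that:
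\begin{enumerate}
\item[(i)] $F_v$ maps each $v$-leaf onto a special Lagrangian;
\item[(ii)] the $F_v$ are mutually homotopic, they have compact closure in $C^\infty(N\times Q,X)$, and every map in the closure is an embedding;
\item[(iii)] some point of $X$ is interior to the image of every map in the closure;
\item[(iv)] the real linear \emph{period map} $Z\colon\R^2\to\C$, defined by $Z(m)=\int_{(F_v)_*p^!m}\Omega$, is an isomorphism.
\end{enumerate}
\end{definition}

By (ii), the map $Z$ does not depend on $v$. The leaves of $F_v$ have phase $\arg Z(v)$. For $n=1$, the straight lines on a flat elliptic curve form a rotating family over $S^1$, with $N=T^2$ and $Q$ a point.

\begin{proposition}\label{prop:conseq}
If $X$ has a rotating family over $S^1$, then (a)--(c) of Theorem \ref{thm:main} hold. If it has one over an arc, then it contains embedded special Lagrangian tori in infinitely many non-proportional classes, with phases dense in an arc.
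\end{proposition}

\begin{proof}
By (iv), $\Gamma=(F_v)_*p^!\Z^2$ is free of rank two. By (iii) and compactness, the open sets $F(N\times\operatorname{int}Q)$, with $F$ in the closure of the family, contain a common ball $U$.

Let $m$ be primitive with $v=m/|m|\in I$. The $v$-leaves fibre $F_v(N\times\operatorname{int}Q)$ by special Lagrangian tori of class $(F_v)_*p^!m$, phase $\arg Z(m)$ and volume $|Z(m)|$. This proves (a), the density of phases, and the last assertion. The count in (b) is the count of primitive lattice points in the ellipse $|Z|\leq V$.

For (c), choose $v$ with $\arg Z(v)=\theta$, and rational $v_j\to v$. A subsequence of $F_{v_j}$ converges smoothly to an embedding $F$. The special Lagrangian equations pass to the limit, so $F$ maps the $v$-leaves to special Lagrangians of phase $\theta$. They are complete because $N$ is compact, and $v$ is irrational for all but countably many $\theta$.
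\end{proof}

We now show that rotating families are stable. Fix embeddings $F_v$ satisfying (ii) and (iii), and a compact domain $W$ whose interior contains the images of all maps in their closure. Put $F_v^\rho(x,b)=F_v(x,\rho b)$. By compactness, the $F^\rho_v$ still satisfy (ii) and (iii) when $\rho<1$ is close enough to $1$. Fix any such $\rho$. The constants below depend on these choices, but not on the Calabi--Yau structure.

\begin{proposition}\label{prop:pairs}
Suppose that the $F_v$ form a rotating family for a $\Lambda$-bounded structure $(\omega,\Omega)$. For rational $v$ in an open connected set $I'\subset I$, let $(\omega',\psi'_v)$ be closed forms which are bounded in $C^\infty$ and exact on the leaves of $F_v$. Suppose that their $C^r$ distance from
\[
\bigl(\omega,\ -\im(e^{-i\arg Z(v)}\Omega)\bigr)
\]
is at most $\varepsilon\leq\Lambda^{-C}$, with $C$ large enough. Then there are embeddings $F'_v$ satisfying (ii) and (iii), at $C^1$ distance $\lesssim\varepsilon$ from $F^\rho_v$, on whose $v$-leaves $\omega'$ and $\psi'_v$ vanish.
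\end{proposition}

\begin{proof}
Define $f_v\colon P\to W$ by $f_v(x,b)=F_v(x,\sin 2\pi b)$, where the sine is applied to each coordinate. By (ii), these maps form a relatively compact set and are uniformly immersive along the leaves. Apply Theorem \ref{thm:mclean} to $f_v$ and $(\omega,e^{-i\arg Z(v)}\Omega)$, with $\Lambda$ replaced by a fixed power of itself, and put
\[
F'_v(x,b)=f'_v\bigl(x,(2\pi)^{-1}\arcsin(\rho b)\bigr).
\]
These maps are bounded in $C^\infty$ and at $C^1$ distance $\lesssim\varepsilon$ from $F_v^\rho$. Being an embedding, lying in a given homotopy class, and having a given point in the interior of the image are $C^1$-open conditions. They therefore hold on a uniform $C^1$-neighborhood of the compact closure of $\{F_v^\rho\}$.
\end{proof}

\begin{corollary}\label{cor:stable}
Suppose that the $F_v$ form a rotating family over $I$ for a $\Lambda$-bounded structure $(\omega,\Omega)$, with $\|Z^{-1}\|\leq\Lambda$. Let $(\omega',\Omega')$ be a Calabi--Yau structure near $W$, at $C^r$ distance at most $\varepsilon\leq\Lambda^{-C}$ from $(\omega,\Omega)$, with $C$ large enough. If $\omega'$ is exact on the leaves of each $F_v$, then $(\omega',\Omega')$ has a rotating family over $I$ at $C^1$ distance $\lesssim\varepsilon$ from $F^\rho_v$.
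\end{corollary}

\begin{proof}
Let $Z'$ be the period map of $\Omega'$. It is determined by integrals over two fixed cycles, so $\|Z'-Z\|\lesssim\varepsilon$. Hence $Z'$ is an isomorphism and $|\arg Z'(v)-\arg Z(v)|\lesssim\varepsilon$ for all $v\in S^1$. The form $\psi'_v=-\im(e^{-i\arg Z'(v)}\Omega')$ has integral zero over each $v$-leaf, so it is exact there. Proposition \ref{prop:pairs} gives embeddings whose leaves are Lagrangian and satisfy $e^{-i\arg Z'(v)}\Omega'=\pm\mathrm{vol}$. The sign is positive because the integral is positive.
\end{proof}

\section{From Tian--Yau spaces to Calabi--Yau hypersurfaces}

The goal of this section is the following theorem, which gives Theorem \ref{thm:main} by Proposition \ref{prop:conseq}.

\begin{theorem}\label{thm:hyp}
For every $n\geq1$, the smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$ whose Ricci-flat metric in the hyperplane class has a rotating family over $S^1$ form a nonempty open set.
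\end{theorem}

\subsection{Lifting to the Tian--Yau space}
Let $Y$ be a Fano $n$-fold, $n\geq2$, with a smooth anti-canonical divisor $D$, and let $M$ be the normal bundle of $D$. Let $(\omega_D,\Omega_D)$ be a Calabi--Yau structure with $\omega_D\in2\pi c_1(M)$, and give $M$ a Hermitian metric with curvature form $\omega_D$. Put $t=-\log|\cdot|^2$ off the zero section. The \emph{Calabi model} is the set $\{t>0\}$ with the Calabi--Yau structure
\begin{equation}\label{eq:calabi}
\omega_\cC=t^{1/n}\omega_D+\tfrac1n\,t^{1/n-1}\,i\partial t\wedge\bar\partial t,\qquad
\Omega_\cC=c\,\frac{d\zeta}{\zeta}\wedge\Omega_D,
\end{equation}
where $\zeta$ is a fibre coordinate and $c\neq0$ is a constant.

\begin{theorem}[\cite{TY}, {\cite[Theorem 3.3 and Proposition 3.4]{HSVZ}}]\label{thm:TY}
The complement $Y\setminus D$ has a complete Calabi--Yau structure $(\omega_{TY},\Omega_{TY})$ with $\omega_{TY}$ exact. There are $\delta_0>0$ and a diffeomorphism $\Psi$ from $\{t>t_0\}$ onto the complement of a compact set in $Y\setminus D$ such that, for all $k$ and with respect to the metric of $\omega_\cC$,
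\[
|\nabla^k(\Psi^*\omega_{TY}-\omega_\cC)|+|\nabla^k(\Psi^*\Omega_{TY}-\Omega_\cC)|=O(e^{-\delta_0\sqrt t}).
\]
\end{theorem}

The circle bundles in the next proof are the model special Lagrangians of \cite{CJL}. What is new is that all directions are perturbed at the same value of $t$.

\begin{proposition}\label{prop:lift}
If $D$ has a rotating family over $I$, then so does $(Y\setminus D,\omega_{TY},\Omega_{TY})$.
\end{proposition}

\begin{proof}
Let $F_v\colon N\times Q\to D$ be the family, and let $\Sigma\to D$ be the unit circle bundle of $M$.

We first claim that $\chi=F_v^*c_1(M)\in\mathrm{H}^2(N,\Z)$ is pulled back from $T^2$. This is clear if $N=T^2$. In general, $\chi$ is independent of $v$, and its real image vanishes on the $v$-leaves for two non-parallel directions $v$. Hence a representative with constant coefficients is a multiple of $dx\wedge dy$. After a change of basis of the structure group, $N$ is the product of a torus and a circle bundle over $T^2$ of some degree $a\geq 0$. If $a=0$, then $\mathrm{H}^2(N,\Z)$ is free and the pull-back of the generator of $\mathrm{H}^2(T^2,\Z)$ is primitive, so the claim holds. If $a>0$, then $dx\wedge dy$ is exact and $\chi$ is torsion. The torsion subgroup of $\mathrm{H}^2(N,\Z)$ has order $a$, and by the Gysin sequence it is generated by that pull-back. This proves the claim.

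It follows that $F_v^*\Sigma\cong\tilde N\times Q$, where $\tilde N$ is a principal $T^{n-1}$-bundle over $T^2$. We need bundle maps $\hat F_v\colon\tilde N\times Q\to\Sigma$ covering the $F_v$ which are mutually homotopic and bounded in $C^\infty$. Choose finitely many members of the family such that every member is $C^0$-close to one of them. Give these mutually homotopic lifts by the covering homotopy property, and lift the others by parallel transport along short geodesics. Then the maps
\[
\tilde F_v\colon\tilde N\times Q\times[-1,1]\to M,\qquad \tilde F_v(x,b,b')=e^{-b'/2}\hat F_v(x,b),
\]
satisfy (ii) and (iii) and take values in the interior of $W=\{|t|\leq2\}$.

For large $T$, identify $W$ with $\{|t-T|\leq2\}$ by scalar multiplication. This preserves the complex structure and $\Omega_\cC$, and it replaces $t$ by $t+T$ in $\omega_\cC$. The resulting structure on $W$ is $\Lambda$-bounded with $\Lambda=O(T)$.

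A leaf of $\tilde F_v$ is the circle bundle over a leaf $L$ of $F_v$ inside a level set of $t$. Both terms of $\omega_\cC$ in \eqref{eq:calabi} vanish on it. The form $\Omega_\cC$ restricts to $ic\,d(\arg\zeta)\wedge\Omega_D|_L$, which has constant phase. So the leaf is special Lagrangian, and the period map of the $\tilde F_v$ is $\pm2\pi ic$ times that of the $F_v$. Thus the fixed maps $\tilde F_v$ form a rotating family for every large $T$.

By Theorem \ref{thm:TY}, the Tian--Yau structure is at $C^r(W)$ distance $\lesssim e^{-\delta_0\sqrt T}$ from the model. For large $T$ this is less than any given negative power of $\Lambda$. Since $\omega_{TY}$ is exact, Corollary \ref{cor:stable} applies.
\end{proof}

\subsection{Passing to the compact hypersurface}
Let $f_1,f_2,f$ be homogeneous polynomials on $\PP^{n+1}$ of positive degrees with $\deg f_1+\deg f_2=\deg f=n+2$. Put
\[
X_\tau=\{f_1f_2+\tau f=0\},\qquad Y_i=\{f_i=0\},\qquad D=Y_1\cap Y_2 .
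\]
We call this degeneration \emph{transverse} if $Y_1$, $Y_2$, $D$ and $D\cap\{f=0\}$ are smooth complete intersections and $X_\tau$ is smooth for small $\tau\neq0$. Let $\omega_\tau$ be the Ricci-flat K\"ahler form in the hyperplane class of $X_\tau$. Sun and Zhang construct it by gluing the Tian--Yau metrics of the $Y_i\setminus D$ to a neck. We need only the following part of their result.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{SZ}}]\label{thm:SZ}
For a transverse degeneration with $n\geq2$, there are scales $\lambda_\tau>0$ and base points for which the K\"ahler manifolds $(X_\tau,\lambda_\tau\omega_\tau)$ converge to $(Y_1\setminus D,\omega_{TY})$ as $\tau\to0$, in the pointed smooth Cheeger--Gromov sense.
\end{theorem}

\begin{proposition}\label{prop:compact}
If $D$ has a rotating family over $I$, then so does $X_\tau$ for every sufficiently small $\tau\neq0$.
\end{proposition}

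\begin{proof}
Let $W\subset Y_1\setminus D$ be a connected compact domain whose interior contains the closure of the family given by Proposition \ref{prop:lift}. Theorem \ref{thm:SZ} gives embeddings $\phi_\tau\colon W\to X_\tau$ under which the rescaled K\"ahler structures converge smoothly. The normalized holomorphic volume forms are parallel. After their phases are adjusted at one point, they converge smoothly to $\Omega_{TY}$.

The volume of $\omega_\tau$ is constant and that of $\omega_{TY}$ is infinite, so $\lambda_\tau\to\infty$. The periods of $\phi_\tau^*(\lambda_\tau\omega_\tau)$ on a finite set of generators of $\mathrm{H}_2(W,\Z)$ lie in $\lambda_\tau\Z$ and tend to zero. Hence these forms are exact for small $\tau$. Now apply Corollary \ref{cor:stable}, with $\Lambda$ fixed. Rescaling the metric does not affect rotating families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
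For $n=1$ every smooth cubic has a rotating family over $S^1$. Let $n\geq2$.

A small family of hypersurfaces is smoothly trivial. By the implicit function theorem, the Calabi--Yau structures vary smoothly in it, and the class of $\omega$ is constant. Openness therefore follows from Corollary \ref{cor:stable}.

By induction, choose a smooth $D\subset\PP^n$ of degree $n+1$ with a rotating family over $S^1$. Regard $\PP^n$ as a hyperplane $\{f_1=0\}$ in $\PP^{n+1}$. Let $f_2$ be a general extension of the equation of $D$, and let $f$ be general. By Bertini's theorem the degeneration is transverse, and Proposition \ref{prop:compact} finishes the proof.
\end{proof}

\section{HyperK\"ahler rotation and degenerations of quintic threefolds}

The quartic surfaces obtained above are themselves close to a degeneration. In this section we remove that restriction, at the cost of replacing $S^1$ by an arc. The use of Ratner's theorem on K3 periods is due to Verbitsky \cite{Ver}. Lequen \cite{Leq} used it in a similar way to transport the Levi-flat hypersurfaces of Koike--Uehara \cite{KU}.

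Let $h$ be a vector of square $4$ in the K3 lattice. It is primitive, and it is unique up to isometry \cite{Huy}. Let $O_h$ be its stabilizer in the isometry group, and put
\[
\mathcal Q=\{w\in h^\perp\otimes\R: w^2=4\}.
\]

\begin{lemma}\label{lem:dense}
If $w\in\mathcal Q$ is not proportional to a rational vector, then $O_h\cdot w$ is dense in $\mathcal Q$.
\end{lemma}

\begin{proof}
The group $\mathbf G=\mathrm{SO}(2,19)^\circ$ acts transitively on $\mathcal Q$, and $\Delta=O_h\cap\mathbf G$ is a lattice in it. The connected stabilizer $\mathbf H\cong\mathrm{SO}(1,19)^\circ$ of $w$ is generated by unipotent elements. It is a maximal connected subgroup, because it acts irreducibly on the quotient of the two Lie algebras. By Ratner's orbit closure theorem \cite{Rat}, either $\Delta\mathbf H$ is dense in $\mathbf G$, or $\Delta\cap\mathbf H$ is a lattice in $\mathbf H$. In the second case, Borel density shows that the fixed space of $\Delta\cap\mathbf H$ is $\R w$. This line is then rational, contrary to the assumption.
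\end{proof}

\begin{proposition}\label{prop:K3}
Every smooth quartic surface $D$, with the Ricci-flat metric in the hyperplane class, has a rotating family over some arc.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:hyp}, fix a quartic $(X_0,\omega_0,\Omega_0)$ with $[\omega_0]=h$ and a rotating family $F_v$ over $S^1$, with period map $Z_0$. Put $\psi_0=-\im\Omega_0$, and let $v_0\in S^1$ satisfy $Z_0(v_0)>0$. Let $(\omega_D,\Omega_D)$ be the structure on $D$, and put $\psi_{D,\theta}=-\im(e^{-i\theta}\Omega_D)$. By hyperK\"ahler rotation, $\omega_0+i\psi_0$ and $\omega_D+i\psi_{D,\theta}$ are holomorphic symplectic forms for new complex structures on $X_0$ and $D$.

Choose $\theta$ so that $[\psi_{D,\theta}]$ is not proportional to a rational class. By Lemma \ref{lem:dense}, there is an isometry $\mathrm{H}^2(D,\Z)\to\mathrm{H}^2(X_0,\Z)$ which sends $[\omega_D]$ to $h$ and $[\psi_{D,\theta}]$ to a class $w$ as close to $[\psi_0]$ as we wish. By the local Torelli theorem, $h+iw$ is the class of a holomorphic symplectic form $\omega'+i\psi'$ on the manifold $X_0$ which is as $C^r$-close to $\omega_0+i\psi_0$ as we wish. After composition with a sign and with reflections in $(-2)$-classes of type $(1,1)$, our isometry preserves the K\"ahler cones. The global Torelli theorem \cite{Huy} then gives a diffeomorphism $\kappa\colon X_0\to D$ with
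\[
\omega'+i\psi'=\pm\kappa^*(\omega_D+i\psi_{D,\theta}).
\]

Let $Z_1$ be the period map of $\Omega_D$ for the maps $\kappa\circ F_v$. We claim that it is an isomorphism. The classes $(\kappa F_v)_*p^!m$ span a plane, because $Z_0$ is injective. This plane is isotropic, because the slices $N\times\{b\}$ are disjoint. It is orthogonal to $\omega_D$, because $\kappa^*[\omega_D]=\pm h$. A class in the kernel of $Z_1$ is thus isotropic and orthogonal to $\omega_D$, $\re\Omega_D$ and $\im\Omega_D$. The orthogonal complement of these three classes is negative definite, which proves the claim.

The period functional of $\psi'$ on $\R^2$ is close to $-\im Z_0$, so it vanishes at some $v_1\in S^1$ close to $v_0$. Equivalently, $Z_1(v_1)$ is a nonzero real multiple of $e^{i\theta}$. For $v$ in a small arc $I'$ around $v_1$ we can therefore write $Z_1(v)\in e^{i\theta(v)}\R$, where $\theta(v)\to\theta$ as $v\to v_1$. For rational $v\in I'$, the forms $\omega'$ and
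\[
\psi'_v=\pm\kappa^*\psi_{D,\theta(v)}
\]
are exact on the leaves of $F_v$. Moreover $\psi'_v$ is close to $\psi'$, which is close to $\psi_0$, and $\arg Z_0(v)$ is close to $0$. If we first take $w$ close enough to $[\psi_0]$ and then take $I'$ small enough, Proposition \ref{prop:pairs} applies. The maps $\kappa\circ F'_v$ form a rotating family over $I'$ in $D$.
\end{proof}

Combining Propositions \ref{prop:K3}, \ref{prop:compact} and \ref{prop:conseq}, we obtain the following.

\begin{theorem}\label{thm:quintic}
Let $X_\tau\subset\PP^4$ be a transverse degeneration with $\deg f_1=1$ and $\deg f_2=4$. For every sufficiently small $\tau\neq0$, the quintic $X_\tau$ has a rotating family over an arc. In particular, it contains embedded special Lagrangian tori in infinitely many non-proportional classes, with phases dense in an arc. \qed
\end{theorem}

\section{Special Lagrangian fibrations of almost full volume}

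In this section $n\geq3$. Let $E=\C/\Z[i]$, and let $G_n$ be the group of sign changes of determinant one, acting on $E^n$. The quotient has a projective crepant resolution $\pi\colon X\to E^n/G_n$ \cite{CH}.

The group $\Z[i]^n\rtimes G_n$ is generated by elements with fixed points, so $E^n/G_n$ and its resolution $X$ are simply connected. There are no $G_n$-invariant holomorphic $k$-forms for $0<k<n$. By the Beauville--Bogomolov decomposition, the Ricci-flat metrics on $X$ and on its small deformations have holonomy $\mathrm{SU}(n)$.

\begin{theorem}\label{thm:kummer}
For every $\epsilon>0$ there is a nonempty $C^\infty$-open set of Calabi--Yau structures on $X$ which have a rotating family over $S^1$ with the following property: the image of every map in its closure has volume greater than $(1-\epsilon)\operatorname{Vol}(X)$.
\end{theorem}

\begin{proof}
Write $z_j=x_j+iy_j$, and let $(\omega_0,\Omega_0)$ be the standard flat structure. The open set $\{0<y_j<1/2\text{ for }2\leq j\leq n\}$ is disjoint from its other $G_n$-translates, and together they have full measure. It therefore embeds, with full measure, in the part $X^\circ$ of $X$ over the smooth locus. For small $a>0$, the subset where $a\leq y_j\leq1/2-a$ for $2\leq j\leq n$ has the form $N\times Q$ with $N=E\times T^{n-1}$. Its $v$-leaves are products of a line in $E$ with real circles. Hence its inclusion, taken for all $v$, is a rotating family for $(\omega_0,\Omega_0)$, with $Z(m_1,m_2)=m_1+im_2$. Choose $a$ and $\rho$ so that $N\times\rho Q$ carries more than $1-\epsilon/2$ of the flat volume, and let $W\subset X^\circ$ be a compact neighborhood of $N\times Q$.

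The fixed loci in $E^n$ have real codimension at least four, so $\mathrm{H}^2(X^\circ,\R)=\mathrm{H}^2(E^n,\R)^{G_n}$. For $n\geq3$ this space is spanned by the forms $dx_j\wedge dy_j$, which vanish on all leaves. Thus every closed $2$-form on $X$ is exact on the leaves.

Let $A$ be an ample class on $X$. By Tosatti's theorem \cite[Theorem 1.1]{Tos}, the Ricci-flat K\"ahler forms in the classes $\pi^*[\omega_0]+\tau A$ converge to $\omega_0$ smoothly on compact subsets of $X^\circ$ as $\tau\to0^+$. Their total volumes converge to the flat volume, so the normalized holomorphic volume forms can be chosen to converge to $\Omega_0$. Corollary \ref{cor:stable} applies to these structures for small $\tau$, and to all Calabi--Yau structures close to them. The resulting embeddings are uniformly $C^1$-close to the inclusion of $N\times\rho Q$, which gives the volume bound.
\end{proof}

\appendix
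\section{Proof of Lemma \ref{lem:higher}}\label{app}

We keep the notation of the proof of Theorem \ref{thm:mclean}, and put $w_j=(u_j,Du_j)$. The assertion is known for $k\leq s$. Let $k>s$, and assume that $\|w_j\|_{k-1}$ is bounded. We write $O(1)$ for a term whose $L^2(P)$ norm has a bound of the kind stated in the lemma.

Let $\Xi=\xi_1\cdots\xi_k$ be a product of fields of the standard frame, and put $\cL=\cL_{\xi_1}\cdots\cL_{\xi_k}$. The bracket of a standard field with $e_i$ is a bounded constant combination of $e_2,\dots,e_n$. So in a product of at most $k$ fields, at least one of which is leafwise, we can move a leafwise factor to the right. Applied to $u_j$, such a product is $O(1)$. The operators $\cL-\Xi$ and $[\cL,S]$ have order at most $k-1$. Therefore
\begin{equation}\label{eq:comm}
\Xi w_j=(\cL u_j,D\cL u_j)+O(1),\qquad [\cL,S]u_j=O(1),\qquad d\bigl([\cL,S]u_j\bigr)=O(1).
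\end{equation}

Next we claim that
\begin{equation}\label{eq:chain}
\cL R(u_j)=\partial_w\cR(x,w_j)\,\Xi w_j+O(1).
\end{equation}
Every other term in the chain rule is a bounded function times a product of derivatives of $w_j$, whose orders lie between $1$ and $k-1$ and add up to at most $k$. A term with at most one such factor is $O(1)$ by induction. A term with two or more is a product of derivatives of $\nabla w_j$ of total order at most $k-2$. Since $\nabla w_j$ is bounded in $L^\infty\cap H^{k-2}$, it is $O(1)$ by the Gagliardo--Nirenberg--Moser product inequality. This proves \eqref{eq:chain}.

Since $\cL$ commutes with $d$ and preserves leafwise exact forms,
\[
\cL u_{j+1}=G\bigl(\cL R_1(u_j),\ \cL R_2(u_j)-[\cL,S]u_{j+1}\bigr).
\]
We apply \eqref{eq:lin1} at order zero only. Its constant $A$ does not depend on $k$, and $\sup|\partial_w\cR(x,w_j)|\leq1/(2A)$. By \eqref{eq:comm} and \eqref{eq:chain},
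\[
\tn{\cL u_{j+1}}_0\leq\tfrac12\,\tn{\cL u_j}_0+C_k ,
\]
where $C_k$ is independent of $j$ and $v$. Since $u_0=0$, we get $\tn{\cL u_j}_0\leq2C_k$ for all $j$. By \eqref{eq:comm}, $\|w_j\|_k$ is bounded. \qed

\begin{thebibliography}{DHKK}

\bibitem[AK]{AK} J. A. \'Alvarez L\'opez and Y. A. Kordyukov, \emph{Long time behavior of leafwise heat flow for Riemannian foliations}, Compositio Math. \textbf{125} (2001).

\bibitem[AFL]{AFL} J. S. Athreya, Y.-W. Fan and H. Lee, \emph{Counting special Lagrangian classes and semistable Mukai vectors for K3 surfaces}, Geom. Dedicata \textbf{217} (2023).

\bibitem[Bry]{Bry} R. L. Bryant, \emph{Some examples of special Lagrangian tori}, Adv. Theor. Math. Phys. \textbf{3} (1999).

\bibitem[CL]{CL} S.-K. Chiu and Y.-S. Lin, \emph{Special Lagrangian submanifolds in K3-fibered Calabi--Yau 3-folds}, preprint (2024).

\bibitem[CJL]{CJL} T. C. Collins, A. Jacob and Y.-S. Lin, \emph{Special Lagrangian submanifolds of log Calabi--Yau manifolds}, Duke Math. J. \textbf{170} (2021).

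\bibitem[CH]{CH} S. Cynk and K. Hulek, \emph{Higher-dimensional modular Calabi--Yau manifolds}, Canad. Math. Bull. \textbf{50} (2007).

\bibitem[DHKK]{DHKK} G. Dimitrov, F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Dynamical systems and categories}, Contemp. Math. \textbf{621} (2014).

\bibitem[EM]{EM} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem[Fil]{Fil} S. Filip, \emph{Counting special Lagrangian fibrations in twistor families of K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[HS]{HS} H.-J. Hein and S. Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem[HSVZ]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

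\bibitem[KU]{KU} T. Koike and T. Uehara, \emph{A gluing construction of K3 surfaces}, arXiv:1903.01444.

\bibitem[Leq]{Leq} F. Lequen, \emph{Non-projective K3 surfaces containing Levi-flat hypersurfaces}, preprint (2021).

\bibitem[Li1]{Li} Y. Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. \textbf{229} (2022).

\bibitem[Li2]{Li2} Y. Li, \emph{Calibrated submanifolds, adiabatic limit, and gradient graphs}, arXiv:2608.19700.

\bibitem[Ma1]{Ma1} H. Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. \textbf{53} (1986).

\bibitem[Ma2]{Ma2} H. Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic functions and moduli I, Springer, 1988.

\bibitem[McL]{McL} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).

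\bibitem[Mo1]{Mo1} J. Moser, \emph{A stability theorem for minimal foliations on a torus}, Ergodic Theory Dynam. Systems \textbf{8}$^*$ (1988).

\bibitem[Mo2]{Mo2} J. Moser, \emph{On the persistence of pseudo-holomorphic curves on an almost complex torus}, Invent. Math. \textbf{119} (1995).

\bibitem[Nom]{Nom} K. Nomizu, \emph{On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. \textbf{59} (1954).

\bibitem[Rat]{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991).

\bibitem[SYZ]{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B \textbf{479} (1996).

\bibitem[SZ]{SZ} S. Sun and R. Zhang, \emph{Complex structure degenerations and collapsing of Calabi--Yau metrics}, arXiv:1906.03368.

\bibitem[TY]{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990).

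\bibitem[Tos]{Tos} V. Tosatti, \emph{Limits of Calabi--Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. \textbf{11} (2009).

\bibitem[Ver]{Ver} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. \textbf{215} (2015); erratum, arXiv:1708.05802.

\end{thebibliography}
\end{document}
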